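\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\JJ}{\mathcal J}
\newcommand{\An}{\mathcal A}
\newcommand{\bd}{\mathbf d}
\newcommand{\ba}{\mathbf a}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Threshold dynamics for wave maps without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

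\begin{abstract}
We classify, with no symmetry assumption, the wave maps $\R^{1+2}\to\Sp^2$ of degree zero and energy $8\pi$ that form a bubble. Such a map converges continuously in time to a bubble--antibubble pair, and it does so in only one time direction. Either one bubble collapses in finite time on top of a static one, at the rate $c(T-t)^2/|\log(T-t)|$, or both collapse in infinite time at two distinct points, at the rate $\exp(-(c+o(1))t^{2/3})$. Both constants are explicit. The second scenario has no equivariant counterpart, and we show that it occurs. The first is incompatible with $C^2$ data. As a consequence, every smooth wave map of degree zero and energy at most $8\pi$ is global and scatters in at least one time direction.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Wave maps}
This paper concerns maps $u:I\times\R^2\to\Sp^2\subset\R^3$ that solve the wave maps equation
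\begin{equation}\label{wm}
\p_t^2u-\Delta u=(|\nabla u|^2-|\p_tu|^2)u .
\end{equation}
We write $\vec u=(u,\p_tu)$ and $\|\cdot\|$ for the norm of $L^2(\R^2)$. The energy space $\HH$ consists of the pairs $(u_0,u_1)$ with $|u_0|=1$, $u_0\cdot u_1=0$ and $\nabla u_0,u_1\in L^2$. Data in $\HH$ launch a solution on a maximal interval $(T_-,T_+)$; see Section \ref{s:cauchy}. The energy and the degree,
\[
E(\vec u)=\tfrac12\big(\|\p_tu\|^2+\|\nabla u\|^2\big),\qquad \deg u=\frac1{4\pi}\int J\,dx\in\mathbb Z,\qquad J:=u\cdot(\p_1u\times\p_2u),
\]
are conserved and scale invariant, and $E\ge4\pi|\deg u|$.

The finite energy harmonic maps are the rational functions of $x_1\pm ix_2$ \cite{EW}, so the nonconstant ones have nonzero degree. Those of degree $\pm1$ will be called \emph{bubbles}. They have energy $4\pi$ and form two families $\MM_\pm$, given by
\[
Q(x)=R\,Q_*\Big(\frac{x-z}{\la}\Big),\qquad Q_*(x)=\frac{(2x_1,2x_2,|x|^2-1)}{1+|x|^2},\qquad R\in O(3),\ z\in\R^2,\ \la>0 .
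\]
We call $z$ the center of $Q$ and $\la$ its scale. The decoupling of a pair $Q_\pm\in\MM_\pm$, and the distance of a map from the decoupled pairs, are measured by
\begin{align*}
\de(Q_+,Q_-)&=\frac{\la_+\la_-}{\la_+^2+\la_-^2+|z_+-z_-|^2},\\
\bd(\vec u)&=\inf_{Q_\pm\in\MM_\pm}\Big(\|\nabla(u-Q_+-Q_-)\|^2+\|\p_tu\|^2+\de(Q_+,Q_-)\Big).
\end{align*}
A solution \emph{bubbles at $T_+$} if there are $t_n\to T_+$, $x_n\in\R^2$ and $r_n>0$ such that $u(t_n,x_n+r_n\,\cdot)$ converges in $H^1_\loc(\R^2)$ to a finite energy map of nonzero degree. Bubbling at $T_-$ is defined in the same way.

\subsection{History and motivation}
The large data theory of \eqref{wm} rests on the following dichotomy of Sterbenz and Tataru, and on its refinement by Lawrie and Oh.

\begin{thm}[{\cite[Theorems 1.3, 1.5]{ST2}, \cite{LO}}]\label{t:ST}
A smooth finite energy wave map either is global and scatters forward in time, or bubbles at $T_+$. If $\deg u=0$ and $E(\vec u)<8\pi$, then it is global and scatters in both directions.
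\end{thm}

Scattering means here that the dispersive norm $S$ of \cite{ST1} is finite. The bubbling in \cite{ST2} is convergence in $H^1_\loc$ of spacetime to a Lorentz transform of a nonconstant harmonic map. Restriction to a generic time slice gives bubbling in our sense.

The dynamics at the threshold $E=8\pi$ has so far been studied under equivariant symmetry. For equivariance classes $k\ge2$, where the threshold is $8\pi k$, Jendrej \cite{J} constructed two-bubble solutions. Jendrej and Lawrie \cite{JL1} proved that every non-scattering threshold solution is a two-bubble in exactly one time direction, and they proved uniqueness in high classes in \cite{JL3}. Rodriguez \cite{Ro} treated the corotational class $k=1$, which is the one relevant to Theorem \ref{t:ST}. He showed that a non-scattering corotational solution with $E=8\pi$ blows up in finite time, with $\la|\log\la|$ comparable to $(T_+-t)^2$, and he constructed such a solution in the energy class. The equivariant theory now includes soliton resolution \cite{DKMM,JL2}, blow-up with prescribed radiation \cite{JLR}, obstructions to smooth radiation \cite{JYZ}, and bubble towers \cite{HK,KP}.

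Much less is known without symmetry. Grinis \cite{Gr} obtained a bubble decomposition inside the light cone along a sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained one for all times, for blow-up with energy slightly above $4\pi$, where there is room for one bubble only. To our knowledge there is no continuous in time result at an energy that allows a bubble and an antibubble to collide. It has also remained open whether global regularity in Theorem \ref{t:ST} extends to the endpoint $E=8\pi$.

\subsection{Main results}
Our first theorem describes all bubbling solutions at the threshold. We write $f\sim g$ if $f/g\to1$.

\begin{thm}[Classification]\label{t:class}
Let $u$ be a finite energy wave map with $\deg u=0$ and $E(\vec u)=8\pi$ that bubbles at $T_+$. Then $u$ does not bubble at $T_-$, and there are $Q_\pm(t)\in\MM_\pm$ such that
\[
\lim_{t\to T_+}\big(\|\nabla(u(t)-Q_+(t)-Q_-(t))\|+\|\p_tu(t)\|\big)=0 .
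\]
Exactly one of the following holds as $t\to T_+$.
\begin{itemize}
\item[(I)] $T_+<\infty$. One bubble converges to a bubble $Q$. The center of the other converges to a point $z_*$, and its scale satisfies
\[
\la(t)\sim\frac{|\nabla Q(z_*)|}{\sqrt8}\,\frac{(T_+-t)^2}{|\log(T_+-t)|}.
\]
\item[(II)] $T_+=\infty$. The centers converge to two points at a distance $D>0$, and
\[
\la_+(t)\sim\la_-(t),\qquad \log\frac1{\la_\pm(t)}\sim\Big(\frac{3t}{\sqrt2\,D}\Big)^{2/3}.
\]
\end{itemize}
\end{thm}

The solution of \cite{Ro} is of type (I). Type (II) cannot be seen in any equivariance class.

\begin{thm}[Existence]\label{t:exist}
There is a finite energy wave map of degree zero and energy $8\pi$ of type {\rm(II)}.
\end{thm}

Solutions that concentrate at several points are known for the scalar energy critical wave equation; see \cite{JM,GJZ}. Our next theorem shows that finite time blow-up at the threshold requires rough data.

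\begin{thm}[Global regularity at the threshold]\label{t:smooth}
A solution of type {\rm(I)} does not belong to $C^2\times C^1$ at any time. Consequently, every smooth wave map with $\deg u=0$ and $E(\vec u)\le8\pi$ is global. It scatters in at least one time direction, and in the other direction it either scatters or is of type {\rm(II)}.
\end{thm}

The convergence in Theorem \ref{t:class} comes from a one-pass theorem, which also holds slightly above the threshold.

\begin{thm}[No return]\label{t:onepass}
For every $\eps>0$ there is $\gamma>0$ with the following property. If $u$ is a wave map of degree zero on $[t_0,t_1]$ with $E(\vec u)\le8\pi+\gamma$, $\bd(\vec u(t_0))\le\gamma$ and $\bd(\vec u(t_1))\le\gamma$, then $\bd(\vec u(t))\le\eps$ for all $t\in[t_0,t_1]$.
\end{thm}

It therefore applies to blow-up at any energy.

\begin{cor}\label{c:cone}
Let $u$ be a finite energy wave map on $[t_0,T)$, of any degree, and let $K_t=\{|x|<T-t\}$. Define $\bd_K(t)$ as $\bd(\vec u(t))$, but with $\nabla u$ and $\p_tu$ multiplied by $\mathbf 1_{K_t}$. If $\liminf_{t\to T}\bd_K(t)=0$, then $\lim_{t\to T}\bd_K(t)=0$.
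\end{cor}

\begin{rem}
Theorem \ref{t:ST} is stated in the literature for smooth maps, and for this reason we assert scattering only for smooth maps. The rest of our analysis takes place in the energy class. We do not decide whether solutions of type (II) can be smooth, and we do not address uniqueness.
\end{rem}

\subsection{Outline}
The overall plan is due to Jendrej and Lawrie \cite{JL1}: one proves that solutions are ejected from the two-bubble regime, and a virial argument then forbids a return. It belongs to the line of threshold and one-pass theorems in \cite{DM,KNS}. Rodriguez \cite{Ro} adapted it to the slow decay of $Q_*$ by means of a logarithmically corrected scale. These proofs use a nonlinear profile decomposition, and they linearize about a two-bubble with a remainder that is small in $L^\infty$. Neither tool is at our disposal without symmetry.

In Section \ref{s:pre} we split the energy density into a holomorphic and an antiholomorphic part, as in Topping's work on almost harmonic maps \cite{To1}. Each part obeys a conservation law, and their conformal barycenters serve as modulation parameters.

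Section \ref{s:mod} contains the main new argument. We do not linearize in the core of a bubble. The core is seen only through the Bogomol'nyi inequality and through the virial and angular momentum identities. In the neck between the bubbles we pass to a weak limit. The bubbles evolve more slowly than waves cross the neck, by the square root of a logarithm, so the limit is harmonic. This yields two equations for two complex amplitudes,
\[
a''=2b+\kappa_1a,\qquad b''=2\beta^2a+\kappa_2b .
\]
The coefficients $\kappa_j$ account for radiation. They are unknown, but they are nonnegative, and this is enough for ejection. For a solution that converges to a two-bubble a monotonicity argument forces $\kappa_j=0$, which gives the sharp rates.

In Section \ref{s:dyn} we prove Theorems \ref{t:onepass} and \ref{t:class}. As in \cite{JL2}, a local compactness lemma takes the place of the profile decomposition. Section \ref{s:reg} shows that a collapsing bubble leaves a singularity on its backward light cone. Section \ref{s:con} constructs a solution of type (II), following the compactness scheme of Merle and Martel \cite{Me,Ma}.

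\section{Preliminaries}\label{s:pre}

We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. We identify $\R^2$ with $\C$ and use polar coordinates $(r,\theta)$.

\subsection{Cauchy theory}\label{s:cauchy}
The following is the small data theory of Tao and Tataru \cite{Tao,Tat}, in the form of \cite[Theorem 1.1]{ST2}, localized by finite speed of propagation. Part (b) follows from the Lipschitz estimate in $\dot H^s\times\dot H^{s-1}$, $s<1$, contained in that theorem, and from Rellich's lemma.

\begin{prop}\label{p:cauchy}
Data in $\HH$ launch a unique maximal solution, with $(\nabla u,\p_tu)$ continuous in $L^2$, that is locally in spacetime a limit of smooth wave maps in the energy norm. The flow has finite speed of propagation and preserves smoothness. There is $\eps_*>0$ such that the following holds.
\begin{itemize}
\item[(a)] If every disc of radius $2r$ carries energy at most $\eps_*$ at time $t_0$, then $u$ exists on $[t_0-r,t_0+r]$.
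\item[(b)] Let $u_n$ have bounded energy and satisfy the hypothesis of {\rm(a)} with the same $r$. If $\vec u_n(t_0)\rightharpoonup\vec u(t_0)$ weakly in $H^1_\loc\times L^2$, then $\vec u_n(t)\rightharpoonup\vec u(t)$ for $|t-t_0|\le r$.
\end{itemize}
\end{prop}

We also use the following compactness statement. It passes from smooth to finite energy solutions by approximation.

\begin{prop}[{\cite[Proposition 5.1]{ST2}}]\label{p:compact}
Let $K$ be a spacetime cube, and let $u_n$ be wave maps on $3K$ whose energy on each time slice is below a small absolute constant. If $\p_tu_n\to0$ in $L^2(3K)$, then a subsequence converges strongly in $H^1(K)$ to a time independent harmonic map.
\end{prop}

Define the energy densities, the momentum density and the stress by
\begin{gather*}
e=\tfrac12(|\p_tu|^2+|\nabla u|^2),\qquad e_\pm=\tfrac12(e\pm J),\qquad P=-\p_tu\cdot\nabla u,\\
S=(\p_ju\cdot\p_ku)_{jk}+\tfrac12(|\p_tu|^2-|\nabla u|^2)\,\mathrm{Id}.
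\end{gather*}
The densities $e_\pm$ are nonnegative because
\begin{equation}\label{bog}
\tfrac12|\nabla u|^2\mp J=\tfrac12|\p_1u\pm u\times\p_2u|^2 .
\end{equation}
In the sense of distributions,
\begin{equation}\label{cons}
\p_t(u\times\p_tu)=\dv(u\times\nabla u),\qquad \p_te+\dv P=0,\qquad \p_tP+\dv S=0,\qquad \p_te_\pm+\dv P_\pm=0,
\end{equation}
where $|P_\pm|\le|\p_tu||\nabla u|$. The last law follows from $\p_tJ=\p_1(u\cdot\p_tu\times\p_2u)+\p_2(u\cdot\p_1u\times\p_tu)$.

View $x$ and $P$ as complex numbers, and let $\varphi$ be a radial cutoff. The third law gives the virial and angular momentum identities in the single formula
\begin{equation}\label{vir}
\frac d{dt}\int\varphi\,\bar xP\,dx=\int\varphi|\p_tu|^2dx+\int r\varphi'(r)\,(S_{rr}+iS_{r\theta})\,dx,
\end{equation}
where $S_{rr},S_{r\theta}$ are components in the orthonormal polar frame. As in \cite{J}, we take $\varphi$ to vary slowly in $\log r$, so that $\sup|r\varphi'|$ is as small as we wish.

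\subsection{Near two-bubble maps}
Regard $(z,\la)$ as a point of the hyperbolic space $\mathbb H^3$. Then $\de(Q_+,Q_-)=1/(2\cosh s)$, where $s$ is the distance between the parameters of $Q_+$ and $Q_-$. Hence $E$, $\bd$ and the measures $e_\pm dx$ are compatible with the action $(u_0,u_1)\mapsto(u_0\circ\Phi,|\Phi'|\,u_1\circ\Phi)$ of the M\"obius transformations $\Phi$ of the plane.

The function $\sqrt{\bd}$ is $1$-Lipschitz in the energy norm. It never vanishes, since the densities $|\nabla(Q_++Q_-)|^2$ cannot converge in $L^1$ along a sequence with $\de\to0$.

We use the rigidity theorem of Bernand-Mantel, Muratov and Simon \cite[Theorem 2.4]{BMS}; see also \cite{To2,HZ}. It states that a finite energy map $v:\R^2\to\Sp^2$ of degree $\pm1$ satisfies
\begin{equation}\label{rigid}
\inf_{Q\in\MM_\pm}\|\nabla(v-Q)\|^2\lesssim\tfrac12\|\nabla v\|^2-4\pi .
\end{equation}

\begin{lem}\label{l:glue}
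Let $\nu,\gamma\ge0$ be small. Suppose that $\vec u\in\HH$ has degree zero and that
\[
E(\vec u)\le8\pi+\gamma,\qquad\int_{1<|x|<2}|\nabla u|^2\le\nu,\qquad\Big|\int_{|x|<1}J\Big|\ge2\pi .
\]
Then $\bd(\vec u)\lesssim\nu+\gamma$. If the last integral is positive, then also $\int_{|x|<1}e_-+\int_{|x|>1}e_+\lesssim\nu+\gamma$.
\end{lem}

\begin{proof}
Choose a circle $\Gamma=\{|x|=r\}$, $1<r<2$, with $\int_\Gamma|\p_\theta u|^2\lesssim\nu$. The harmonic extensions of $u|_\Gamma$ to either side, projected to $\Sp^2$, have energy $O(\nu)$. They give two maps $u_{\rm in}$ and $u_{\rm out}$, equal to $u$ inside and outside $\Gamma$ respectively. Their degrees are opposite and nonzero, and
\[
\tfrac12\|\nabla u_{\rm in}\|^2+\tfrac12\|\nabla u_{\rm out}\|^2+\tfrac12\|\p_tu\|^2\le8\pi+\gamma+C\nu .
\]
So the degrees are $\pm1$, and both energy excesses and $\|\p_tu\|^2$ are $O(\nu+\gamma)$. By \eqref{bog} this proves the last assertion. By \eqref{rigid} there are bubbles $Q_{\rm in},Q_{\rm out}$ with
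\[
\|\nabla(u_{\rm in}-Q_{\rm in})\|^2+\|\nabla(u_{\rm out}-Q_{\rm out})\|^2\lesssim\nu+\gamma ,
\]
and therefore $\|\nabla(u-Q_{\rm in}-Q_{\rm out})\|^2\lesssim\nu+\gamma$.

If the parameter of a bubble lies at distance $s$ from the hemisphere spanned by $\Gamma$, then the fraction $(1+e^{2s})^{-1}$ of its energy lies on the other side of $\Gamma$. Thus the parameters of $Q_{\rm in}$ and $Q_{\rm out}$ lie on opposite sides of the hemisphere, each at distance at least $\frac12|\log(\nu+\gamma)|-C$. Hence $\de\lesssim\nu+\gamma$.
\end{proof}

Applying the lemma on a large annulus gives the following.

\begin{cor}\label{c:bub}
Let $\vec u_n\in\HH$ have degree zero and $\limsup E(\vec u_n)\le8\pi$. If $u_n(x_n+r_n\,\cdot)$ converges in $H^1_\loc$ to a finite energy map of nonzero degree, then $\bd(\vec u_n)\to0$.
\end{cor}

Let $\eps_0>0$ be a small absolute constant, which will be decreased finitely many times. We say that $\vec u$ is \emph{near a two-bubble} if
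\[
\deg u=0,\qquad\bd(\vec u)\le\eps_0,\qquad E(\vec u)\le8\pi+\bd(\vec u)^2 .
\]
An absolutely continuous finite measure $m\ne0$ has a unique \emph{conformal barycenter} $(z,\la)$, defined by $\int Q_*((x-z)/\la)\,dm=0$; see \cite{DE}.

\begin{lem}\label{l:mod}
If $\vec u$ is near a two-bubble, there are $Q_\pm\in\MM_\pm$ whose parameters $(z_\pm,\la_\pm)$ are the barycenters of $e_\pm dx$ and such that, with $g=u-Q_+-Q_-$ and $\de=\de(Q_+,Q_-)$,
\begin{gather}
\|\nabla g\|^2+\|\p_tu\|^2\lesssim\de\asymp\bd(\vec u),\label{gsmall}\\
\big\|e_\pm-\tfrac12|\nabla Q_\pm|^2\big\|_{L^1}+\|S\|_{L^1}\lesssim\sqrt\de .\label{L1}
\end{gather}
If a solution is near a two-bubble on an interval, the parameters are $C^1$ there and
\begin{equation}\label{speed}
|z_\pm'|+|\la_\pm'|\lesssim\sqrt\de .
\end{equation}
\end{lem}

\begin{proof}
Write $\bd=\bd(\vec u)$, and take a pair $Q_\pm$ that realizes the infimum up to a factor $2$. After a M\"obius transformation both bubbles are centered at $0$, with $\la_+=s<1$, $\la_-=1/s$ and $s^2\asymp\de$.

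As $\bd\to0$, the map $u(s\,\cdot)$ approaches $Q_+(s\,\cdot)$ plus a constant in $H^1_\loc$. The constant tends to zero, because both maps take values in $\Sp^2$. Hence, given an integer $N$, the integrals $\int_{|x|<2^k}J$ with $0\le k\le N$ are close to $4\pi$ if $\eps_0$ is small. (The same argument near infinity shows that maps with small $\bd$ necessarily have degree zero.)

On one of the annuli $2^k<|x|<2^{k+1}$, $0\le k<N$, we have $\int|\nabla u|^2\lesssim\bd/N+4^N\de$. Lemma \ref{l:glue} gives $\bd\lesssim\bd/N+4^N\de+\bd^2$. Fixing $N$ large, we obtain \eqref{gsmall} for this pair.

With $k=0$, the same lemma shows that $e_+=e\mathbf 1_{|x|<1}$ and $e_-=e\mathbf 1_{|x|>1}$ up to $O(\de)$ in $L^1$. This gives the bound for $e_\pm$ in \eqref{L1}. The trace of $S$ is $|\p_tu|^2$, and its trace free part vanishes on conformal maps. Since $\int|\nabla Q_+||\nabla Q_-|\lesssim\sqrt\de$, the bound for $S$ follows, in the original coordinates as well.

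Return to the original coordinates, and translate and rescale so that $Q_+$ has parameters $(0,1)$. The function $(z,\la)\mapsto\int Q_*((x-z)/\la)|\nabla Q_+|^2dx$ vanishes at $(0,1)$, and its derivative there is diagonal with nonzero entries. By \eqref{L1} and the implicit function theorem, the barycenter of $e_+dx$ is a nondegenerate zero within $O(\sqrt\de)$ of $(0,1)$. The same holds for $e_-$. Moving the parameters of $Q_\pm$ to the barycenters preserves all the estimates.

Finally, by \eqref{cons} the time derivative of $\int Q_*((x-z)/\la)e_\pm dx$ at fixed $(z,\la)$ is continuous and is $O(\la^{-1}\|\p_tu\|)$. The implicit function theorem gives \eqref{speed}.
\end{proof}

Along a solution we choose the orthogonal matrices in $Q_\pm(t)$ measurably; no further regularity is needed. The last lemma of this section says that a solution which is not close to a two-bubble must move.

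\begin{lem}\label{l:move}
There is $\eta>0$ such that for all $\eps,\vartheta\in(0,1)$ there is $c>0$ with the following property. Let $u$ be a solution of degree zero with $E(\vec u)\le8\pi+c$ and $\bd(\vec u(t_0))\ge\eps$. Suppose that at time $t_0$ every disc of radius $r$ carries energy at most $\eta$, and that $B(x_0,r)$ carries exactly $\eta$. If $u$ is defined on an interval $K$ of length $\vartheta r$ with endpoint $t_0$, then
\[
\int_K\int_{B(x_0,r/c)}|\p_tu|^2\,dx\,dt\ge c|K| .
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_n$ with $c=1/n$, $r=1$, $x_0=0$ and $K=[0,\vartheta]$. For $t\in K$ the unit discs carry energy $O(\eta)$. If $\eta$ is small, Proposition \ref{p:compact} gives a subsequence that converges in $H^1_\loc((0,\vartheta)\times\R^2)$ to a finite energy harmonic map $\omega$.

Since $\p_tu_n\to0$ locally in $L^2$, we have $u_n(0)\to\omega$ in $L^2_\loc$. By the energy law in \eqref{cons}, the energy densities at time $0$ converge weakly to $\frac12|\nabla\omega|^2$. Hence $u_n(0)\to\omega$ in $H^1_\loc$, and $\omega$ has energy $\eta$ in the unit disc. So $\deg\omega\ne0$, and Corollary \ref{c:bub} contradicts $\bd(\vec u_n(0))\ge\eps$.
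\end{proof}

\section{The modulation method for two-bubble solutions}\label{s:mod}

Throughout this section $u$ is a solution that is near a two-bubble on an interval $I$. Put
\begin{gather*}
\la=\min(\la_+,\la_-),\qquad\mu=\max(\la_+,\la_-),\qquad\ell^2=\la_+^2+\la_-^2+|z_+-z_-|^2,\\
L=\tfrac12|\log\de|,\qquad\rho=\la/\sqrt\de,\qquad\Theta=\rho\sqrt L .
\end{gather*}
Here $\ell$ is the size of the configuration, $\rho$ is the radius of the neck around the smaller bubble, and $\Theta$ is the time scale of the motion. We will often use
\[
\de=\frac{\la\mu}{\ell^2},\qquad\rho=\ell\sqrt{\la/\mu},\qquad\la\le\sqrt\de\,\ell\le\rho\le\ell,\qquad L=\log\frac\rho\la .
\]
The \emph{intrinsic time} $\sigma$ is defined by $d\sigma=dt/\Theta(t)$.

If $\la_j\le\ell/10$, the gradient of the other bubble is $O(\mu/\ell^2)=O(\sqrt\de/\rho)$ on $B(z_j,\ell/2)$. Therefore
\begin{equation}\label{local}
\|\nabla(u-Q_j)\|_{L^2(B(z_j,r))}\lesssim\sqrt\de\,(1+r/\rho)\qquad\text{for }r\le\ell/2 .
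\end{equation}
The \emph{dipole} of $Q_j=R_jQ_*((\cdot-z_j)/\la_j)$ is the $3\times2$ matrix $\ba_j=2\la_jR_j|_{\R^2}$. It has norm $2\la_j$, and for $|x-z_j|\ge\la_j$
\begin{equation}\label{dip}
Q_j(x)=Q_j(\infty)+\ba_j\frac{x-z_j}{|x-z_j|^2}+O\Big(\frac{\la_j^2}{|x-z_j|^2}\Big).
\end{equation}
This expansion may be differentiated.

\subsection{Slow variation of the parameters}
The bound \eqref{speed} is not sharp for the small scale. The next lemma gains a factor $\sqrt L$. The functional $Z$ in its proof plays the role of the corrected scale of \cite{Ro}.

\begin{lem}\label{l:step}
There is $c_0>0$ such that the following holds for $t_0,t\in I$ with $|t-t_0|\le c_0\Theta(t_0)$. The ratios $\la_\pm(t)/\la_\pm(t_0)$ and $\ell(t)/\ell(t_0)$ lie in $[\frac12,2]$, and, with the right side evaluated at $t_0$,
\begin{equation}\label{step}
|\ba_j(t)-\ba_j(t_0)|\lesssim
\begin{cases}\la\big(|t-t_0|/\Theta+L^{-1}\big)&\text{if }\la_j\le L^2\la,\\ \la_j/L&\text{if }\la_j>L^2\la .\end{cases}
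\end{equation}
\end{lem}

\begin{proof}
By a continuity argument we may assume that the ratios lie in $[\frac14,4]$ between $t_0$ and $t$. Then $\de\asymp\de(t_0)$. By \eqref{speed}, the centers and scales move by at most $C\sqrt\de\,\Theta=C\la\sqrt L\le C\ell\sqrt{\de L}$. This improves the bound for $\ell$, and also the bound for $\la_j$ if $\la_j>L^2\la$. We place the origin at $z_j(t_0)$.

Suppose that $\la_j\le L^2\la$. With the parameters frozen at $t_0$, set
\begin{equation}\label{annulus}
\An=\{L^5\la<|x|<\rho/L\},\qquad L'=L-6\log L,\qquad Z(t)=\int_{\An}u(t,x)\otimes\frac x{|x|^2}\,dx .
\end{equation}
Constants do not contribute to $Z$. By the Poincar\'e inequality on circles and \eqref{local}, the contribution of $u-Q_j$ is at most $C\|\nabla(u-Q_j)\|_{L^1(\An)}\lesssim\rho\sqrt\de/L=\la/L$. By \eqref{dip}, on $\An$ we have
\[
Q_j=Q_j(\infty)+\ba_j(t)\frac x{|x|^2}+O\Big(\frac{L^4\la^2}{|x|^2}\Big).
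\]
Thus
\begin{equation}\label{Z}
Z(t)=\pi L'\ba_j(t)+O(\la/L).
\end{equation}
On the other hand $|Z'|\lesssim\sqrt L\,\|\p_tu\|\lesssim\sqrt{\de L}=L\la/\Theta$. This proves the first line of \eqref{step}. It also improves the bound for $\la_j$ if $c_0$ and $\eps_0$ are small.

Suppose that $\la_j>L^2\la$, and let $B=B(0,\la_j)$. We have $\|u(t)-u(t_0)\|\lesssim\la\sqrt L$. Modulo constants, the norm of $g$ in $L^2(B)$ is $O(\la_j\sqrt\de)$, and that of the smaller bubble is $O(\la\sqrt{\log(\la_j/\la)})$. All three quantities are $O(\la_j/L)$, and so is the motion of $z_j$ and $\la_j$. Hence $(R_j(t)-R_j(t_0))Q_*$ is within $O(1/L)$ of a constant in $L^2(B(0,1))$. The function $1$ and the components of $Q_*$ are linearly independent, so $|R_j(t)-R_j(t_0)|\lesssim1/L$.
\end{proof}

In particular $\la_\pm$, $\ell$, $\de$ and $\Theta$ change by a bounded factor when $\sigma$ changes by $1$.

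\subsection{The reduced equations}

\begin{prop}\label{p:ode}
Consider a sequence of solutions that are near a two-bubble on intervals $I_n\ni0$. Assume that $\de(0)\to0$ and that the $\sigma$-distance from $0$ to each end of $I_n$ tends to infinity. Number the bubbles so that $\la_1(0)\le\la_2(0)$. Along a subsequence, $\la_1(0)/\la_2(0)\to\beta\in[0,1]$, and there are an open interval $\JJ\ni0$ and functions $a,b\in W^{2,\infty}_\loc(\JJ;\C\setminus\{0\})$ with the following properties.
\begin{itemize}
\item[(i)] With $t=\Theta(0)\tau$, locally uniformly in $\tau\in\JJ$,
\[
\frac{\la_1(t)}{\la_1(0)}\to|a|,\qquad\frac{\la_2(t)}{\la_2(0)}\to|b|,\qquad\frac{\ell(t)}{\ell(0)}\to1,\qquad\frac{\Theta(t)}{\Theta(0)}\to\vartheta:=\frac{\min(|a|,|b|/\beta)}{\sqrt{|ab|}} .
\]
The integral $\int d\tau/\vartheta$ diverges at both ends of $\JJ$.
\item[(ii)] There are bounded (locally) functions $\kappa_1,\kappa_2\ge0$ such that
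\begin{gather}
a''=2b+\kappa_1a,\qquad b''=2\beta^2a+\kappa_2b,\label{ode}\\
|a'|^2+\kappa_1|a|^2+\beta^{-2}\big(|b'|^2+\kappa_2|b|^2\big)\le4\re(a\bar b).\label{oen}
\end{gather}
If $\beta=0$, then $b$ is constant, $\kappa_2=0$, and the terms containing negative powers of $\beta$ are omitted.
\item[(iii)] Up to an isometry of the domain, $\ba_1(t)/\la_1(0)$ converges locally uniformly to the map $x\mapsto2a(\tau)\bar x$, with values in a fixed plane of $\R^3$ identified with $\C$. If $\beta=0$, this plane is the limit of the ranges of $\nabla Q_2(z_1)$.
\end{itemize}
\end{prop}

\begin{proof}
We suppress the index $n$. In this proof $\de,\la,L,\rho,\Theta$ denote the values at time $0$, and all estimates are uniform for $\tau$ in compact sets. After a reflection and a translation, $Q_1\in\MM_+$ and $z_1(0)=0$.

\smallskip\noindent\emph{Step 1: convergence of the bubbles.}
Consider a bounded range of $\sigma$. By Lemma \ref{l:step} the parameters stay comparable to their initial values, $L(t)/L\to1$, and the centers and scales move by $O(\la\sqrt L)=o(\rho)$. By \eqref{step}, the matrices $\ba_j(\Theta\tau)/\la_j(0)$ are Lipschitz in $\tau$ up to $o(1)$. For $j=2$ and $\beta=0$ they are constant up to $o(1)$. By the Arzel\`a--Ascoli theorem and a diagonal argument, they converge locally uniformly on an open interval $\JJ$, which corresponds in the limit to $\sigma\in\R$. This proves (i), with $|a|$ and $|b|$ defined as the limits.

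Put $y=x/\rho$. If $\beta>0$, then after a rotation $z_2/\rho\to y_2:=i\beta^{-1/2}$, and we set $Y=\C\setminus\{0,y_2\}$. If $\beta=0$, then $\rho/\ell\to0$, and we set $Y=\C\setminus\{0\}$. Locally uniformly on $\JJ\times Y$,
\[
\de^{-1/2}\nabla_yQ_1\to\nabla A,\qquad\de^{-1/2}\nabla_yQ_2\to\nabla B .
\]
Here $A$ is a dipole field at $0$, that is, a matrix applied to $y/|y|^2$. If $\beta>0$, then $B$ is a dipole field at $y_2$. If $\beta=0$, then $B$ is linear and independent of $\tau$. The matrix of $A$ and the matrix $\nabla B(0)$ are conformal, with norms $2|a|$ and $2|b|$.

By \eqref{gsmall}, $\nabla_yu\to0$ in $L^2_\loc(Y)$. Also $\|u(t)-u(0)\|_{L^2_y}\lesssim\sqrt{\de L}\to0$. So $u$ converges in $L^2_\loc$, uniformly in $\tau$, to a constant $p\in\Sp^2$. We identify $p^\perp$ with $\C$ in such a way that $p\,\times$ is multiplication by $i$.

\smallskip\noindent\emph{Step 2: the energy in the neck.}
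Fix $\tau$. We claim that $\nabla A$ and $\nabla B$ take values in $p^\perp$, that $A$ is holomorphic and that $B$ is antiholomorphic. We may then define $a$ and $b$ by
\[
A=2a/y,\qquad\bar\p B(0)=2b ,
\]
and (iii) follows. We also claim that
\begin{equation}\label{kin}
\limsup_{n\to\infty}\frac{\|\p_tu\|^2}{8\pi\de}\le4\re(a\bar b).
\end{equation}
In proving these claims we may pass to further subsequences.

By Fatou's lemma there are a disc $D=\{|y|<r\}$, $\frac18<r<\frac14$, and points $p_n\in u(\p D)$ such that $W_n=\de^{-1/2}(u-p_n)$ is bounded in $H^1(\p D)$. Then $W_n$ converges weakly in $H^1(\p D)$ and in $H^1_\loc(Y)$ to $W=A+B+G$, where $\nabla G\in L^2(\R^2)$. Since $p_n\cdot W_n=-\frac12\sqrt\de\,|W_n|^2$, we have $p\cdot W=0$. A nonzero dipole field has infinite energy near its pole, and a nonzero linear field has infinite energy at infinity. So the components of $A$ and $B$ along $p$ are constant, and we may regard $A,B,G$ as complex valued.

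Since $\deg u=0$,
\begin{equation}\label{split}
E(\vec u)-8\pi=\tfrac12\|\p_tu\|^2+\int_D\big(\tfrac12|\nabla u|^2-J\big)+\int_{D^c}\big(\tfrac12|\nabla u|^2+J\big)+2\Big(\int_DJ-4\pi\Big).
\end{equation}
Let $[f,h]=\frac12\oint_{\p D}\im(\bar f\,dh)$. This is a symmetric real bilinear form. By Stokes' theorem, $[f,f]=\int_D(|\p f|^2-|\bar\p f|^2)$ if $f$ has finite energy in $D$, and $[f,f]=-\int_{D^c}(|\p f|^2-|\bar\p f|^2)$ if $f$ has finite energy in $D^c$.

By \eqref{L1}, $\int_DJ\to4\pi$. Modulo $4\pi\mathbb Z$, this integral equals the boundary integral of a primitive of the area form on $\Sp^2\setminus\{-p_n\}$. Hence
\[
\int_DJ-4\pi=\oint_{\p D}\frac{p_n\cdot(u\times du)}{1+p_n\cdot u}=\de\,[W,W]+o(\de).
\]
The left side of \eqref{split} is at most $o(\de)$. Divide by $\de$, and use \eqref{bog} and weak lower semicontinuity. We obtain
\begin{equation}\label{lsc}
\limsup\frac{\|\p_tu\|^2}{2\de}+2\int_D|\bar\p W|^2+2\int_{D^c}|\p W|^2+2[W,W]\le0 .
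\end{equation}
Both integrals are therefore finite, which forces $\bar\p A=0$ and $\p B=0$. Now
\begin{align*}
2\int_D|\bar\p(B+G)|^2+2[B+G,B+G]&=2\int_D|\p G|^2,\\
2\int_{D^c}|\p(A+G)|^2+2[A,A]+4[A,G]&=2\int_{D^c}|\p G|^2 .
\end{align*}
So the last three terms of \eqref{lsc} add up to $2\|\p G\|^2+4[A,B]$. By the residue theorem $4[A,B]=-16\pi\re(a\bar b)$. This proves \eqref{kin}.

If $\beta>0$, our choice of $y_2$ gives
\begin{equation}\label{second}
B=\frac{2b/\beta}{\overline{y-y_2}},\qquad\p A(y_2)=2\beta a .
\end{equation}

\smallskip\noindent\emph{Step 3: the remainder vanishes on average.}
The fields $\de^{-1/2}\nabla_yg$ are bounded in $L^\infty_\tau L^2_y$. Let $F$ be a weak limit as a function of $(\tau,y)$. It is curl free. Passing to the limit in $u\cdot\nabla u=0$ gives $p\cdot F=0$. In the variables $(\tau,y)$ the first law in \eqref{cons} reads
\[
L^{-1/2}\,\p_\tau\big(u\times\rho\,\de^{-1/2}\p_tu\big)=\dv_y\big(u\times\de^{-1/2}\nabla_yu\big),
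\]
and $\rho\,\de^{-1/2}\p_tu$ is bounded in $L^2_y$. Since $L\to\infty$ and $A,B$ are harmonic, we get $\dv F=0$ on $\JJ\times Y$. A square integrable field that is curl free and divergence free on $Y$ vanishes, because isolated singularities of $L^2$ holomorphic functions are removable. Hence $\de^{-1/2}\nabla_yg\rightharpoonup0$.

\smallskip\noindent\emph{Step 4: the virial identity around the first bubble.}
Given $\omega>0$, let $0\le\varphi\le1$ be a radial function of $y$, equal to $1$ near $0$, supported in $|y|<\frac14$, with $|r\varphi'|\le\omega$. Define the complex quantities
\[
X=\int\varphi\,x\,e\,dx,\qquad\Pi=\int\varphi P\,dx,\qquad V=\int\varphi\,\bar xP\,dx-\frac{\bar X\Pi}{4\pi}.
\]
By \eqref{local} we have $\int\varphi e=4\pi+O(\sqrt\de)$ and $\int\varphi|x-z_1|e\lesssim\la$. Thus $X=4\pi z_1+O(\la)=O(\la\sqrt L)$. Also $|\Pi|\lesssim\sqrt\de$. The energy on the support of $\nabla\varphi$ is $O(\de)$, so \eqref{cons} gives $\frac d{dt}X=\Pi+O(\de)$ and $\frac d{dt}\Pi=O(\de/\rho)$. By \eqref{vir},
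\begin{equation}\label{Vprime}
\frac{dV}{dt}=8\pi\de\,k_n+\int r\varphi'(S_{rr}+iS_{r\theta})\,dx+o(\de),\qquad k_n:=\frac1{8\pi\de}\Big(\int\varphi|\p_tu|^2-\frac{|\Pi|^2}{4\pi}\Big).
\end{equation}
Insert $\nabla u=\nabla(Q_1+Q_2)+\nabla g$ in the integral and divide by $\de$. The terms quadratic in $(\nabla g,\p_tu)$ are $O(\omega)$, with a constant independent of $\varphi$. The terms linear in $\nabla g$ tend to zero weakly in $\tau$, by Steps 1 and 3. The remaining terms converge uniformly. For the static field $A+B$,
\[
S_{rr}+iS_{r\theta}=2e^{-2i\theta}\,\overline{\p A}\,\bar\p B=-4\bar a\,r^{-2}\,\bar\p B ,
\]
which has mean $-8\bar ab/r^2$ on circles. Therefore
\begin{equation}\label{Vlim}
\frac d{d\tau}\frac V{8\pi\de\Theta}=k_n+2\bar ab+O(\omega)+(\text{terms that tend weakly to }0).
\end{equation}
Moreover the left side is bounded, for fixed $\varphi$.

\smallskip\noindent\emph{Step 5: identification of $V$ and $k_n$.}
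Let $U$ be the projection of $u$ to $p^\perp=\C$, let $\An$ and $L'$ be as in \eqref{annulus} with $t_0=0$, and put
\[
\zeta_n(\tau)=\frac1{4\pi L'\la}\int_{\An}\frac U{\bar x}\,dx .
\]
The proof of \eqref{Z} applies on every bounded range of $\sigma$, and it shows that $\zeta_n\to a$ locally uniformly. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\int_{\An}|\p_tu|^2\ge8\pi\de\,\frac{L'}L\,|\zeta_n'|^2 .
\end{equation}

Note that $\de\Theta=\la\sqrt{\de L}$. Our estimates for $X$ and $\Pi$ give $V=\int\varphi\,\overline{(x-z_1)}P\,dx+o(\de\Theta)$. In this integral, $\p_tu$ is paired with $|x-z_1|$ times first derivatives of $u$. So we may discard any part of the latter factor whose $L^2$ norm is $o(\la\sqrt L)$.

By \eqref{local}, the part coming from $u-Q_1$ has norm $O(\la)$. The part coming from $Q_1$ on $\operatorname{supp}\varphi\setminus\An$ has norm $O(\la\sqrt{\log L})$. On $\An$, by \eqref{dip} and (iii), we may replace $z_1$ by $0$ and $Q_1$ by $w=2\la a/x$. Since $r\p_rw=-w$ and $\p_\theta w=-iw$, the density $\bar xP$ becomes $\bar w\,\p_tU$. Consequently
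\[
\frac V{8\pi\de\Theta}=\bar a\,\zeta_n'+o(1).
\]
The left side is bounded and uniformly Lipschitz. It follows that $\zeta_n'\to a'$ locally uniformly, and that $a\in W^{2,\infty}_\loc$.

Let $B_0=\{|x|<L^5\la\}$. The energy in $\operatorname{supp}\varphi\setminus B_0$ tends to zero. For every unit vector $\nu$ we have $\int_{B_0}|\p_\nu u|^2\to\|\p_\nu Q_*\|^2=4\pi$. Hence $|\Pi|^2\le4\pi\int_{B_0}|\p_tu|^2+o(\de)$. With \eqref{CS} this gives
\[
|a'|^2-o(1)\le k_n\le\frac1{8\pi\de}\int_{|y|<1/4}|\p_tu|^2dx .
\]

\smallskip\noindent\emph{Step 6: conclusion.}
Take weak-$*$ limits in \eqref{Vlim}, first as $n\to\infty$ and then as $\omega\to0$. We obtain $(\bar aa')'=k+2\bar ab$, with a real function $k\ge|a'|^2$. Writing $k=|a'|^2+\kappa_1|a|^2$ gives the first equation in \eqref{ode}.

If $\beta>0$, then $\la_2\asymp\la$, and Steps 4 and 5 apply to the second bubble in the reflected variable $\overline{y-y_2}$. By \eqref{second}, the pair $(a,b)$ is then replaced by $(b/\beta,\beta a)$. This gives the second equation, with $\beta^{-2}(|b'|^2+\kappa_2|b|^2)$ in the place of $k$. The discs of radius $\frac14$ around $0$ and $y_2$ are disjoint, so \eqref{oen} follows from \eqref{kin} and Fatou's lemma.
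\end{proof}

\begin{lem}\label{l:ode}
In Proposition \ref{p:ode}, the function $|ab|$ is not bounded on $\JJ$. Suppose that it is bounded on $\JJ\cap[0,\infty)$.
\begin{itemize}
\item[(a)] If $\beta=0$, then $\JJ=(-\infty,1)$ and $a=b\,(1-\tau)^2$.
\item[(b)] If $\beta>0$ and $\JJ\supset[0,\infty)$, then $\beta=1$ and $a=b=a(0)e^{-\sqrt2\tau}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\JJ=(\tau_-,\tau_+)$, $f_1=|a|^2$, $f_2=|b|^2$ and $h=\re(a\bar b)$. By \eqref{ode} and \eqref{oen},
\[
h\ge0,\qquad f_1''\ge4h,\qquad f_2''\ge4\beta^2h,\qquad|a'|^2\le4h,\qquad|b'|^2\le4\beta^2h .
\]
Assume that $|ab|$ is bounded near $\tau_+$. We claim that
\begin{equation}\label{end}
f_1'\to0,\qquad f_2'\to0,\qquad\liminf h=0\qquad\text{as }\tau\to\tau_+ .
\end{equation}

If $\tau_+<\infty$, then $a$ and $b$ are Lipschitz up to $\tau_+$. One of their limits vanishes, since $\int d\tau/\vartheta$ diverges. So $h$, $a'$ and $b'$ tend to zero.

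Let $\tau_+=\infty$. If $\beta=0$, then $f_1$ is bounded. If $\beta>0$, then the convex functions $f_1,f_2$ cannot both tend to infinity. In either case one of the functions whose second derivative controls $h$ is nonincreasing, and so $\int_0^\infty h<\infty$. Then $a',b'\in L^2(0,\infty)$, and $f_j=o(\tau)$. A nonnegative convex function of sublinear growth has derivative tending to zero. This proves \eqref{end}.

If $|ab|$ were bounded on $\JJ$, then $f_1'$ would tend to zero at both ends. By convexity $f_1''=0$, and so $h=0$. Then \eqref{oen} gives $a'=0$ and $\kappa_1=0$, and \eqref{ode} gives $b=0$. This is a contradiction.

Now assume only that $|ab|$ is bounded near $\tau_+$. By \eqref{end} and convexity, $f_1',f_2'\le0$ on $\JJ$. Put $H=4h-|a'|^2-\beta^{-2}|b'|^2$. Then
\[
H\ge\kappa_1f_1+\beta^{-2}\kappa_2f_2\ge0,\qquad H'=-\kappa_1f_1'-\beta^{-2}\kappa_2f_2'\ge0 .
\]
Since $H\le4h$ and $\liminf h=0$, we conclude that $H=0$. Hence $\kappa_1=\kappa_2=0$.

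If $\beta=0$, then $a''=2b$ is a nonzero constant, so $\tau_+<\infty$ and $a(\tau_+)=a'(\tau_+)=0$. Since $|a(0)|=|b|=1$, this gives $\tau_+=1$ and the formula for $a$. The divergence of $\int d\tau/\vartheta$ gives $\tau_-=-\infty$.

In case (b), $w=\beta a-b$ solves $w''=-2\beta w$, and $w'\in L^2(0,\infty)$. So $w=0$, and $|a(0)|=|b(0)|$ forces $\beta=1$. Finally, $a$ is a bounded solution of $a''=2a$ on $[0,\infty)$.
\end{proof}

\subsection{Ejection}

\begin{prop}\label{p:eject}
If $\eps_0$ is small enough, there is $M>0$ such that the following holds for every solution that is near a two-bubble on an interval $I$.
\begin{itemize}
\item[(a)] $\de(t)\lesssim\eps_04^{-s/M}$, where $s$ is the $\sigma$-distance from $t$ to the ends of $I$. In particular $s<\infty$.
\item[(b)] On $I$, the size $\ell$ varies by at most a factor $2$, the centers move by at most $\inf_I\ell$, and $\int_I\sqrt\de\,dt\le\inf_I\ell$.
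\item[(c)] If $I=[t_0,T_+)$, then $\sigma\to\infty$ as $t\to T_+$, and $\de(t')\lesssim\de(t)\,4^{-(\sigma(t')-\sigma(t))/M}$ for $t_0\le t\le t'$.
\end{itemize}
\end{prop}

\begin{proof}
There are $M$ and $\eps_0$ such that
\begin{equation}\label{three}
4\de(t)\le\sup\{\de(t'):|\sigma(t')-\sigma(t)|\le M\}
\end{equation}
whenever this range of $\sigma$ lies in $I$. Indeed, counterexamples with $M\to\infty$ and $\eps_0\to0$ would yield a limit in Proposition \ref{p:ode} with $|ab|\le4$ on $\JJ$, against Lemma \ref{l:ode}. Iterating \eqref{three} gives (a).

On a compact subinterval of $I$, (a) gives
\[
\int\sqrt\de\,dt=\int\la\sqrt L\,d\sigma\le\int\ell\sqrt{\de L}\,d\sigma\lesssim\sqrt{\eps_0|\log\eps_0|}\,\max\ell .
\]
Decreasing $\eps_0$, we obtain (b) from \eqref{speed}.

Suppose that $\sigma$ is bounded on $[t_0,T_+)$. By Lemma \ref{l:step}, $\la_\pm$ and $\Theta$ stay between positive constants, so $T_+<\infty$. By \eqref{gsmall}, discs of a fixed small radius carry energy at most $\eps_*$, provided that $\eps_0$ is small. This contradicts Proposition \ref{p:cauchy}(a).

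Finally let $\de^*(s)$ be the supremum of $\de$ over $\{\sigma\ge s\}$. By \eqref{three}, $\de^*(s+M)\le\de^*(s)/4$. So $\de^*(s)$ is the supremum over $\{s\le\sigma\le s+M\}$. By Lemma \ref{l:step} it is comparable to the value of $\de$ at $\sigma=s$. This proves (c).
\end{proof}

\section{Dynamics of non-scattering threshold solutions}\label{s:dyn}

We abbreviate $\bd(\vec u(t))$ to $\bd(t)$.

\subsection{Proof of Theorem \ref{t:onepass}}
We may assume that $\eps$ is small compared with $\eps_0$ and with the constant $\eta$ of Lemma \ref{l:move}. Suppose that $\bd>\eps$ at some time. Replace $[t_0,t_1]$ by the component of $\{\bd\ge\sqrt\gamma\}$ that contains this time. Then $\bd(t_0)=\bd(t_1)=\sqrt\gamma$, and $E\le8\pi+\bd^2$ throughout. So $u$ is near a two-bubble wherever $\bd\le\eps$. We derive a contradiction when $\gamma$ is small in terms of $\eps$.

\smallskip\noindent\emph{Splitting the time interval.}
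By \eqref{gsmall} and Lemma \ref{l:step}, there is an absolute constant $C_1$ such that $\bd$ changes by less than a factor $C_1$ in time $c_0\Theta$, as long as $\bd\le\eps$. Let
\[
F=\{t\in[t_0,t_1]:\bd(t)\ge\eps/C_1\}.
\]
Let $I_1,\dots,I_m$ be the closures, in increasing order, of those components of $\{\bd<\eps\}$ that are not contained in $F$. There are finitely many by uniform continuity. We have $t_0\in I_1$ and $t_1\in I_m$, and the gaps between the $I_i$ lie in $F$. Let $\ell_i$ and $x_i$ be the values of $\ell$ and $z_+$ at some time in $I_i$.

Each $I_i$ has an endpoint at which $\bd=\eps$. The adjacent subinterval of $I_i$ of length $c_0\Theta\gtrsim\sqrt\eps\,\ell_i$ lies in $F$. Hence
\begin{equation}\label{sizes}
\sum_i\ell_i\lesssim\eps^{-1/2}|F| .
\end{equation}

\smallskip\noindent\emph{Location of the energy.}
By Proposition \ref{p:eject}(b) and \eqref{gsmall}, for $t\in I_i$ the energy outside $B(x_i,C\eps^{-1/2}\ell_i)$ is $O(\eps)$. By finite speed of propagation, the same holds during the following gap if the radius is increased by the length of that gap. The enlarged disc meets the disc attached to $I_{i+1}$, since both contain most of the energy at the left endpoint of $I_{i+1}$. Place the origin at $x_1$. By \eqref{sizes} there is $R_0=C_\eps|F|$, with $C_\eps\ge1$, such that the energy outside $B(0,R_0)$ is less than $\eta$ for all $t\in[t_0,t_1]$.

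\smallskip\noindent\emph{A lower bound for the kinetic energy.}
For $t\in F$, choose $r(t)$ so that the largest energy in a disc of radius $r(t)$ equals $\eta$. Then $r(t)\le R_0$, and a maximizing disc meets $B(0,R_0)$. Put $\vartheta=1/(2C_\eps)$. Since $t_1-t_0\ge|F|$, there is an interval $K_t\subset[t_0,t_1]$ of length $\vartheta r(t)$ with endpoint $t$. If $\gamma$ is small, Lemma \ref{l:move} gives
\[
\int_{K_t}\int_{B(0,R)}|\p_tu|^2\ge c_\eps|K_t|,\qquad R=C_\eps'|F| .
\]
By the Vitali covering lemma,
\begin{equation}\label{lower}
\int_{t_0}^{t_1}\int_{B(0,R)}|\p_tu|^2\,dx\,dt\ge\tfrac15c_\eps|F| .
\end{equation}

\smallskip\noindent\emph{The virial identity.}
On $F$ we have $\|S\|_{L^1}\lesssim1$. On the intervals $I_i$ we use \eqref{L1} and Proposition \ref{p:eject}(b). With \eqref{sizes}, this gives
\[
\int_{t_0}^{t_1}\|S\|_{L^1}\,dt\lesssim|F|+\sum_i\ell_i\lesssim\eps^{-1/2}|F| .
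\]
Given $\omega>0$, choose $\varphi\ge0$ equal to $1$ on $B(0,R)$, with $|r\varphi'|\le\omega$, and supported in $B(0,\Lambda R)$, where $\Lambda$ depends only on $\omega$. Integrate the real part of \eqref{vir} over $[t_0,t_1]$. At the endpoints $\|\p_tu\|\le\gamma^{1/4}$. So \eqref{lower} yields
\[
c_\eps|F|\lesssim\Lambda C_\eps'\gamma^{1/4}|F|+\omega\,\eps^{-1/2}|F| .
\]
This is false if we first take $\omega$ small and then $\gamma$ small. \qed

\begin{proof}[Proof of Corollary \ref{c:cone}]
Let $\bd_K(t_n)\to0$ with $t_n\uparrow T$. The energy in $K_t$ is nonincreasing, so it tends to $8\pi$. For $t'<t$, the energy in $2K_t$ at time $t$ is at most the energy in $\{|x|<(T-t')+(T-t)\}$ at time $t'$. Letting $t\to T$ and then $t'\to T$, we see that the energy in $2K_t\setminus K_t$ tends to zero.

Cap off $\vec u(t_n)$ along a circle in this annulus, as in Lemma \ref{l:glue}, and let $\tilde u_n$ be the solution with the resulting data. It has degree zero and energy $8\pi+o(1)$, and it agrees with $u$ in the cone. Its energy outside the cone is $o(1)$ uniformly in time. By Proposition \ref{p:cauchy}(a) it exists on $[t_n,T)$. Its distance $\bd$ differs from $\bd_K$ by $o(1)$, uniformly on this interval. Now apply Theorem \ref{t:onepass} to $\tilde u_n$ on $[t_n,t_m]$ for all $m>n$.
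\end{proof}

\subsection{Proof of Theorem \ref{t:class}}\label{s:class}
By Corollary \ref{c:bub}, $\liminf_{t\to T_+}\bd(t)=0$. By Theorem \ref{t:onepass}, $\bd(t)\to0$. If $u$ also bubbled at $T_-$, the same theorem would give $\bd\equiv0$, which is impossible.

Thus $u$ is near a two-bubble on some interval $[t_0,T_+)$, and \eqref{gsmall} gives the decomposition. By Proposition \ref{p:eject} and \eqref{speed}, the centers and scales converge, and $\ell\to\ell_*>0$. Since $\de\to0$, we have $\la\to0$. Let $\mu_*=\lim\mu$. For any sequence $t_n\to T_+$, Proposition \ref{p:ode} applies to the solutions $u(t_n+\cdot)$. By Proposition \ref{p:eject}(c), $|ab|$ is bounded for $\tau\ge0$. In the rest of the proof, constants may depend on $u$.

\smallskip\noindent\emph{Case 1: $\mu_*>0$.}
Here $\Theta\asymp\sqrt{\de L}$, so Proposition \ref{p:eject}(c) gives
\[
T_+-t=\int_{\sigma(t)}^\infty\Theta\,d\sigma\lesssim\Theta(t).
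\]
In particular $T_+<\infty$. For every sequence $t_n\to T_+$ we have $\beta=0$, and by Lemma \ref{l:ode}(a) $\vartheta=1-\tau$. For fixed $\tau\in(0,1)$, it follows that
\[
\tau\,\Theta(t_n)\le T_+-t_n\le\big(\tau+C(1-\tau)+o(1)\big)\Theta(t_n).
\]
Therefore $T_+-t\sim\Theta(t)$. Since $\Theta^2=\ell^2L\la/\mu$ and $L\sim\frac12|\log\la|$, we obtain
\[
\la(t)\sim\frac{\mu_*}{\ell_*^2}\,\frac{(T_+-t)^2}{|\log(T_+-t)|}.
\]

As $\int^{T_+}\|\p_tu\|\,dt<\infty$, the maps $u(t)$ converge in $L^2_\loc$. Every limit point of the larger bubble differs from this limit by a constant. The constant vanishes, because both maps are sphere valued. So the larger bubble converges to a bubble $Q$, and $u(t)\to Q$ in $L^2_\loc$. If $z_*$ is the limit of the center of the smaller bubble, then $|\nabla Q(z_*)|=\sqrt8\,\mu_*/\ell_*^2$. This is (I).

\smallskip\noindent\emph{Case 2: $\mu_*=0$.}
Then the limits of the centers are at distance $D=\ell_*$. By \eqref{speed} and Proposition \ref{p:eject}(c),
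\[
\mu(t)\lesssim\int_{\sigma(t)}^\infty\sqrt{\de L}\,d\sigma\lesssim\sqrt{\de(t)L(t)} .
\]
Since $\de\asymp\la\mu$, this means $\mu\lesssim L\la$. So the first line of \eqref{step} eventually applies to both bubbles. Summing it over consecutive steps gives
\[
\mu(t)\lesssim\int_{\sigma(t)}^\infty\la\,d\sigma\lesssim\int_{\sigma(t)}^\infty\sqrt\de\,d\sigma\lesssim\sqrt{\de(t)} ,
\]
that is, $\mu\lesssim\la$. Hence $\Theta\asymp\sqrt L$, and $T_+=\infty$.

For every sequence $t_n\to\infty$ we now have $\beta>0$ and $\vartheta\asymp1$, so $\JJ\supset[0,\infty)$. Lemma \ref{l:ode}(b) gives, as $t\to\infty$,
\[
\la_+\sim\la_-,\qquad\Theta\sim D\sqrt L,\qquad L(t+\Theta(t))-L(t)\to\sqrt2 .
\]
Define $s_{k+1}=s_k+\Theta(s_k)$. Then $L(s_k)\sim\sqrt2\,k$, and so $s_k\sim\frac{\sqrt2}3D\,L(s_k)^{3/2}$. Finally $\log(1/\la_\pm)=L+O(1)$, and $L$ changes by $O(1)$ on $[s_k,s_{k+1}]$. This is (II). \qed

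\section{Finite time blow-up requires rough data}\label{s:reg}

Let $u$ be of type (I). We reverse time and translate, so that $u$ is defined for $0<t\le t_1$ and blows up at the origin as $t\to0$. Here $t_1$ is any time in the interval of existence. Let $Q_1(t)$ be the smaller bubble, and put $v=u-Q$ and $\p v=(\p_tv,\nabla v)$. Constants may depend on $u$ and $t_1$. For small $t$, Section \ref{s:class} and \eqref{speed} give
\[
\de\asymp\la\asymp t^2/|\log t|,\qquad|z_1|\lesssim t^2 .
\]

\begin{prop}\label{p:rough}
We have $v=0$ for $|x|\ge t$. For all small $h>0$,
\[
\|\p v(t_1)\|_{L^2(t_1-2h<|x|<t_1)}\gtrsim h/|\log h| .
\]
\end{prop}

\begin{proof}
\emph{Step 1: energy estimates.}
Since $u\cdot\p_tu=0$ and $Q$ is harmonic,
\[
\tfrac12\p_t|\p v|^2-\dv(\p_tv\cdot\nabla v)=|\nabla Q|^2\,v\cdot\p_tv .
\]
By Gronwall's inequality, the integral of $|\p v|^2+|\nabla Q|^2|v|^2$ over $\{|x|>t-s\}$ is bounded by a constant times its value at any earlier time $t>\max(s,0)$. For $s<0$ this integral tends to zero as $t\to0$. So $v=0$ for $|x|\ge t$.

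By \eqref{gsmall}, the larger bubble $Q_2(t)$ therefore satisfies $\|\nabla(Q_2-Q)\|_{L^2(|x|>1)}\lesssim\sqrt\la$ for small $t$. The bubbles form a finite dimensional family of real analytic maps, and $Q_2\to Q$. So the same bound holds on $\R^2$, and
\begin{equation}\label{vQ}
\|\nabla(v-Q_1)\|+\|\p_tv\|\lesssim\sqrt\la .
\end{equation}

Fix a small $\eps>0$, and let $h$ be small in terms of $\eps$. Put $r_h=\eps\sqrt{\la(h)}=o(h)$ and
\[
\Omega_t=\{\max(r_h,t-2h)<|x|<t\},\qquad h/2\le t\le t_1 .
\]
Then
\begin{equation}\label{shell}
\|\p v\|_{L^2(\Omega_t)}\lesssim h,\qquad\|v\|_{L^2(\Omega_t)}\lesssim h\,\|\nabla v\|_{L^2(\Omega_t)}\lesssim h^2,\qquad|\Omega_t|\lesssim ht .
\end{equation}
The first bound follows from \eqref{vQ} for $t\le3h$, and then from the energy estimate with $s=2h$ for $t\ge3h$. The second is Poincar\'e's inequality, since $v=0$ on $|x|=t$.

\smallskip\noindent\emph{Step 2: a test function.}
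Let $\psi$ be smooth and nonincreasing, with $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. The function
\[
\xi(t,x)=\int_{\Sp^1}\psi\Big(\frac{t-x\cdot\omega}h\Big)\,\omega_1\,d\omega
\]
solves the linear wave equation and has the form $f(t,r)\cos\theta$. It vanishes for $t-|x|\ge2h$ and for $|x|\le t\le h/2$. Near the axis,
\[
\nabla\xi=d(t)e_1+O(|x|/h^2),\qquad d(t)=-\frac\pi h\psi'(t/h)\ge0,\qquad\int d(t)\,dt=\pi .
\]
Let $\chi$ be radial, equal to $0$ for $|x|\le r_h$ and to $1$ for $|x|\ge2r_h$, with $|\nabla\chi|\lesssim1/r_h$. Put $\phi=\chi\xi$. For $x\in\Omega_t$, only an arc of length $O(\sqrt{h/t})$ contributes to $\xi$. Hence
\begin{equation}\label{phi}
|\phi|+|\p_\theta\phi|+h|\p\phi|\lesssim\sqrt{h/t}\qquad\text{on }\Omega_t .
\end{equation}

Let $n$ and $m=Q\times n$ be a smooth orthonormal tangent frame along $Q$ that is parallel along the rays from the origin. The tangential parts of $\nabla n$ and $\nabla m$ are $\alpha\,x^\perp m$ and $-\alpha\,x^\perp n$, for a smooth function $\alpha$. Put $w=n\cdot v$.

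Test the first law in \eqref{cons} with $\phi m$, after subtracting $\dv(Q\times\nabla Q)=0$. We use
\[
u\times\p u-Q\times\p Q=Q\times\p v+v\times\p Q+v\times\p v,\qquad Q\cdot v=-\tfrac12|v|^2 .
\]
The linear terms that arise are
\begin{align*}
\p\phi\;m\cdot(Q\times\p v)&=\p\phi\,(\p w-v\cdot\p n),&
\nabla\phi\cdot(v\cdot\nabla n)&=\alpha\,\p_\theta\phi\,(m\cdot v)+O(|\nabla\phi||v|^2),\\
m\cdot(v\times\nabla Q)&=O(|v|^2),&
\phi\,\nabla m\cdot(Q\times\nabla v)&=\alpha\phi\,m\cdot\p_\theta v ,
\end{align*}
together with $\phi\,\nabla m\cdot(v\times\nabla Q)=O(|\phi||v|)$. We integrate the term containing $\p_\theta v$ by parts. By \eqref{shell} and \eqref{phi}, all error terms are bounded by
\[
\int_{h/2}^{t_1}\!\int_{\Omega_t}(|\phi|+|\p_\theta\phi|)|v|+(|\phi|+|\p\phi|)\,|v|\,(|v|+|\p v|)\lesssim h^3+h^{5/2}.
\]
Therefore
\[
\Big|\iint(\nabla\phi\cdot\nabla w-\p_t\phi\,\p_tw)\Big|\lesssim\int|\phi||\p_tv|\,dx\,\Big|_{t=t_1}+h^{5/2}.
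\]
Integrate by parts once more, using that $\xi$ solves the wave equation. By \eqref{shell} and \eqref{phi}, we obtain
\begin{equation}\label{green}
\Big|\iint\nabla\chi\cdot(w\nabla\xi-\xi\nabla w)\,dx\,dt\Big|\lesssim h\,\|\p v(t_1)\|_{L^2(\Omega_{t_1})}+h^{5/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: the dipole.}
The integrand in \eqref{green} is supported where $|x|\asymp r_h$ and $t\asymp h$. By \eqref{dip}, \eqref{vQ} and \eqref{shell}, on this set
\[
w=n(0)\cdot\ba_1(t)\frac x{|x|^2}+\tilde w,\qquad\|\nabla\tilde w(t)\|_{L^2(r_h<|x|<2r_h)}\lesssim\sqrt{\la(h)},
\]
with a constant independent of $\eps$. Constants do not contribute to the integral, because $\xi$ is odd. By Poincar\'e's inequality, the contribution of $\tilde w$ is $O(r_h\sqrt{\la(h)})=O(\eps\la(h))$. The dipole contributes
\[
2\pi\int d(t)\;n(0)\cdot\ba_1(t)e_1\,dt+o(\la(h)).
\]

Consider any sequence $h\to0$. By Proposition \ref{p:ode}(iii), Lemma \ref{l:ode}(a) and $\Theta(h)\sim h$, along a subsequence
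\[
\ba_1(sh)/\la(h)\to s^2\ba_*\qquad\text{uniformly for }s\in[1,2],
\]
where $\ba_*$ is conformal, of norm $2$, with range $T_{Q(0)}\Sp^2$. Choose $n(0)=\frac12\ba_*e_1$. If $\eps$ is small, the left side of \eqref{green} is then at least $\la(h)$. Since $h^{5/2}=o(\la(h))$ and $\la(h)\asymp h^2/|\log h|$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Suppose that a solution of type (I) satisfies $\vec u(t_1)\in C^2\times C^1$. Then $\p v(t_1)$ is $C^1$ and vanishes for $|x|\ge t_1$. So its norm in Proposition \ref{p:rough} is $O(h^{3/2})$, which is a contradiction.

Now let $u$ be smooth, with degree zero and $E(\vec u)\le8\pi$. By Theorem \ref{t:ST} we may assume that $E(\vec u)=8\pi$, and in each time direction $u$ either is global and scatters, or bubbles. By Theorem \ref{t:class} it bubbles in at most one direction. We have just excluded type (I), so in that direction it is of type (II), and in particular global.
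\end{proof}

\section{Construction of an infinite time blow-up solution}\label{s:con}

\subsection{Proof of Theorem \ref{t:exist}}
We work with maps that are even in $x_1$. The flow preserves this class, and such maps have degree zero. The reflection exchanges $e_+$ and $e_-$. So whenever an even map is near a two-bubble, $\la_+=\la_-$ and the centers are mirror images.

For $s_n\to0$, let
\[
u_{0,n}(x)=Q_*\Big(\frac{(|x_1|-1,\,x_2)}{s_n}\Big).
\]
Its energy is twice the energy of a bubble in a half plane, and hence is less than $8\pi$. Choose an even tangent field $u_{1,n}$ with $E(u_{0,n},u_{1,n})=8\pi$, and let $u_n$ be the corresponding solution. By Corollary \ref{c:bub}, $\bd(\vec u_n(0))\to0$.

By parts (a) and (c) of Proposition \ref{p:eject}, $u_n$ is not near a two-bubble on its whole interval of existence. So $\bd$ reaches $\eps_0$ in at least one time direction. After reversing time if necessary, translating in $t$ and $x_2$, and rescaling, we may assume that $u_n$ is near a two-bubble on an interval $[0,T_n]$, and that
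\[
\bd(\vec u_n(0))=\eps_0,\qquad\bd(\vec u_n(T_n))\to0,\qquad\ell(0)=1,\qquad|z_\pm(0)|\le1 .
\]

By Proposition \ref{p:eject}(b), on $[0,T_n]$ we have $\ell\asymp1$ and $|z_\pm|\lesssim1$. Hence $\la_\pm\asymp\sqrt\de$ and $\Theta\asymp\sqrt L$. Normalize $\sigma(0)=0$. Lemma \ref{l:step} gives $1\lesssim L\lesssim1+\sigma$, so $\sigma(T_n)\to\infty$ and
\[
\sigma(t)\lesssim t\lesssim(1+\sigma(t))^{3/2}.
\]
In particular $T_n\to\infty$. By Lemma \ref{l:step} and Proposition \ref{p:eject}(a), for every $T>0$ and all sufficiently large $n$,
\begin{equation}\label{twosided}
e^{-C(1+t)}\lesssim\de(t)\lesssim e^{-ct^{2/3}}\qquad\text{for }0\le t\le T,
\end{equation}
with constants independent of $n$ and $T$.

By the lower bound and \eqref{gsmall}, the hypothesis of Proposition \ref{p:cauchy}(a) holds on $[0,T]$ with a radius independent of $n$. Pass to a subsequence along which $\vec u_n(0)$ converges weakly. By repeated use of Proposition \ref{p:cauchy}(b), the limit launches a solution $u$ on $[0,\infty)$, and $\vec u_n(t)\rightharpoonup\vec u(t)$ for every $t\ge0$. This solution is even, so it has degree zero, and $E(\vec u)\le8\pi$.

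For each fixed $t$, the bubbles of $u_n(t)$ range over a compact subset of $\MM_\pm$. Weak lower semicontinuity and \eqref{twosided} give $\bd(\vec u(t))\lesssim e^{-ct^{2/3}}$. Hence $E(\vec u)=8\pi$, and $u$ bubbles at $T_+=\infty$. By Theorem \ref{t:class} it is of type (II). \qed

\end{document}
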